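\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb R}
\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\Sp{\mathbb S^{N-1}}
\def\Om{\Omega}
\def\bOm{\overline\Omega}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\Ds{(-\Delta)^s}
\def\one{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Fractional elliptic PDEs in arbitrary open sets]{Schauder Estimates
for Fractional Elliptic PDEs in Arbitrary Open Sets and State Constraints up
to the Boundary}
\author{Claude}
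\date{Autonomous unpublished manuscript}

\keywords{Fractional Laplacian, arbitrary open sets, boundary Harnack
principle, Schauder estimates, boundary unique continuation, state
constraints.}
\subjclass[2020]{35R11, 35B65, 35B60, 31B25, 49K20}

\begin{document}

\begin{abstract}
This paper develops a boundary regularity theory for the fractional Dirichlet
problem $\Ds u=f$ that makes no assumption on the bounded open set $\Om$. For
every $s\in(0,1)$ and H\"older continuous $f$, the quotient of $u$ by the
torsion function is H\"older continuous up to the boundary, with an exponent
and a constant independent of the shape of $\Om$. For $s<1/2$ we prove
Schauder estimates of every order. If $f\in C^{k,\gamma}$ and $\gamma<1-2s$,
then at each point of $\bOm$ the function $u$ agrees to order $k+\gamma+2s$
with a solution whose datum is a polynomial of degree at most $k$. The
restriction on the exponents is sharp, and for $s=1/2$ there is an expansion
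with a logarithmic loss. The main tool is a coercivity inequality with
weights of arbitrarily high order. For $s<1/2$ it also gives strong unique
continuation from the boundary of any Lipschitz domain. As an application, we
derive optimality conditions for control problems in arbitrary open sets with
state constraints that may be active at the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\RR^N$ ($N\ge1$) be a nonempty bounded open set, about which
nothing else is assumed, and let $0<s<1$. Our aim is to describe the boundary
behavior of the solution $u=G_\Om f$ of
\begin{equation}\label{eq:state}
\begin{cases}
\Ds u=f&\text{in }\Om,\\
u=0&\text{in }\RR^N\setminus\Om .
\end{cases}
\end{equation}
We are motivated by the state constrained optimal control problem
\begin{equation}\label{eq:ocp}
\min J(u,z)\quad\text{subject to}\quad u=G_\Om z,\qquad
u\le u_b\ \text{ in }\Om,\qquad z\in Z_{ad}.
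\end{equation}
It was introduced by Antil, Verma and Warma \cite{AVW}, following the work of
Casas \cite{Casas} for $s=1$. Their analysis rests on the continuity of $u$
up to the boundary, which they prove in Lipschitz domains, and on a Slater
condition that forces $u_b>0$ on $\partial\Om$. In a general open set $u$
need not be continuous on $\bOm$. Moreover, even in a ball this Slater
condition excludes the sign constraint $u\le0$.

We show that all the boundary irregularity of $u$ is carried by a few fixed
functions. The first one is the torsion function $\tau_\Om:=G_\Om1$. For
$\Om\subset B_1$ we prove that
\begin{equation}\label{eq:main1}
\|u/\tau_\Om\|_{C^\gamma(\bOm)}\le C\|f\|_{C^\gamma(\bOm)},
\end{equation}
where $\gamma>0$ and $C$ depend only on $N$ and $s$. The next ones are the
solutions with polynomial data. Let $s<1/2$, $0<\gamma<1-2s$ and
$f\in C^{k,\gamma}(\RR^N)$. We prove that for every $x_0\in\bOm$ there is a
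polynomial $P$ of degree at most $k$ such that
\begin{equation}\label{eq:main2}
|u(x)-G_\Om P(x)|\le C\|f\|_{C^{k,\gamma}}\,|x-x_0|^{k+\gamma+2s},
\qquad x\in\Om ,
\end{equation}
with $C$ independent of $\Om$ and $x_0$. This is the pointwise Schauder
estimate with the full interior gain of $2s$ derivatives. It holds at cusps,
on fractal boundaries and at points that are irregular in the sense of Wiener.

The boundary regularity of \eqref{eq:state} has been studied extensively. Let
$d$ be the distance to $\partial\Om$. Ros-Oton and Serra \cite{RS14} proved
that $u/d^s$ is H\"older continuous in $C^{1,1}$ domains. Higher order
estimates are due to Grubb \cite{Grubb} in smooth domains and to Abatangelo
and Ros-Oton \cite{AR} in $C^{k,\alpha}$ domains. For optimal integral
estimates in Lipschitz domains we refer to the recent papers \cite{CFR,MY}.
The results closest to \eqref{eq:main1} are the boundary Harnack principles.
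Quotients of nonnegative solutions are H\"older continuous in Lipschitz
domains, with an exponent that depends on the domain \cite{Bogdan,RS19}. In
arbitrary open sets they are bounded \cite{SW,BKK,RS19}, and Bogdan,
Kulczycki and Kwa\'snicki \cite{BKK} proved that they have boundary limits.
To the best of our knowledge, no H\"older estimate for these quotients was
known without geometric assumptions, and no expansion of arbitrary order was
known even in Lipschitz domains.

We now describe the main difficulties and the contributions of the paper.
\begin{itemize}
\item {\bf H\"older continuity of quotients.} The usual iteration needs a
ball inside $\Om$ at every scale in order to absorb the nonlocal tails. We
let the tail itself decide whether the upper or the lower bound is improved.
This gives \eqref{eq:main1} and a H\"older boundary Harnack principle in
every open set, for all $s\in(0,1)$ (Theorem~\ref{thm:holder}).

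\item {\bf State constraints up to the boundary.} We obtain multipliers for
\eqref{eq:ocp}, with controls acting in the interior, when $u_b$ is a
H\"older multiple of $\tau_\Om$, for instance $u_b=0$
(Theorem~\ref{thm:ocp}).

\item {\bf Coercivity with singular weights.} Without regularity one cannot
flatten the boundary or classify blow-up limits. We show instead that $\Ds$,
corrected by a Taylor polynomial, is coercive for the weight
$|x|^{2s-N-2\kappa}$ whenever $k+2s<\kappa<k+1$
(Proposition~\ref{prop:coercive}). Coercivity passes to functions supported
in any set, which is why $\Om$ plays no role. The integer $k$ is arbitrary,
but the interval is nonempty only for $s<1/2$.

\item {\bf Schauder estimates and their exact range.} The estimate
\eqref{eq:main2} is our main result (Theorem~\ref{thm:schauder}). Let
$N\ge2$, and suppose that neither $\beta>0$ nor $\beta+2s$ is an integer.
Then the expansion of order $\beta+2s$ holds for all $f\in C^\beta$ and all
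bounded open sets \emph{if and only if there is no integer between $\beta$
and $\beta+2s$} (Theorem~\ref{thm:sharp}). For $s=1/2$ we obtain expansions
of every order with a logarithmic loss (Theorem~\ref{thm:half}).

\item {\bf Unique continuation from the boundary.} Strong unique continuation
is known at interior points \cite{FF,Ruland} and at the boundary of $C^{1,1}$
domains \cite{DFV}. For $s<1/2$ we prove it under an interior corkscrew
condition, hence in all Lipschitz domains, and for bounded measurable
potentials (Theorem~\ref{thm:ucp}).
\end{itemize}

Several ingredients are classical. Weighted positivity as a tool for
arbitrary domains goes back to Maz'ya \cite{Mazya}. It was applied to $\Ds$
by Eilertsen \cite{Eilertsen}, with the fundamental solution as the weight.
Power weights and kernels corrected by Taylor polynomials appear in the
Carleman estimates of Jerison and Kenig \cite{JK}. The use of the Mellin
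transform follows Kondrat'ev \cite{Kondratev}, and the operator $\Ds$ modulo
polynomials was studied in \cite{DSV}. The new point is that positivity
returns at arbitrarily high orders.

The paper is structured as follows. Section~\ref{s:not} collects notation and
known facts. In Section~\ref{s:state} we prove \eqref{eq:main1} and solve the
adjoint equation with a measure on $\bOm$. Section~\ref{s:ocp} treats the
control problem. The weighted inequality is proved in Section~\ref{s:weight}.
We apply it to Schauder estimates in Section~\ref{s:higher} and to unique
continuation in Section~\ref{s:ucp}.

\section{Notation and preliminaries}\label{s:not}

We write $B_r$ for the open ball of radius $r$ about the origin,
$A_\rho:=\{\rho\le|x|<2\rho\}$, and $\cP_k$ for the polynomials of degree at
most $k\in\NN_0$. Unless otherwise stated, the constants $c,C>0$ depend only
on $N$ and $s$. Let $\nu(y):=C_{N,s}|y|^{-N-2s}$ be the kernel of $\Ds$,
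normalized so that the symbol is $|\xi|^{2s}$. We set
\begin{gather*}
\cE(u,v):=\frac12\iint(u(x)-u(y))(v(x)-v(y))\,\nu(x-y)\,dx\,dy,\\
\|w\|_{\mathbb L^1_s}:=\int_{\RR^N}\frac{|w(y)|}{(1+|y|)^{N+2s}}\,dy .
\end{gather*}
For a bounded open set $D$, let $H_0^s(D)$ be the closure of $C_c^\infty(D)$
in $H^s(\RR^N)$. If $D$ is Lipschitz, this is the space
$\widetilde W_0^{s,2}(D)$ of \cite{AVW}.

In order to have solutions defined at every point, we use the stable process
$(X_t)$ generated by $-\Ds$. With $T_D:=\inf\{t\ge0:X_t\notin D\}$ we set
\[
G_Df(x):=\mathbb E_x\int_0^{T_D}f(X_t)\,dt,\qquad \tau_D:=G_D1 .
\]
Thus $G_Df=0$ outside $D$. The following facts are standard, see
\cite{Book,BKK,FOT}.

\begin{proposition}\label{prop:green}
Let $D$ be a bounded open set and $f$ a bounded Borel function.
\begin{enumerate}[(a)]
\item $G_Df$ is bounded and is continuous in $D$. It belongs to $H_0^s(D)$,
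and $\cE(G_Df,v)=\int fv\,dx$ for all $v\in H^s_0(D)$.
\item If $f\ge0$, then $G_Df$ is nonnegative and increases with $D$. We have
$\tau_D>0$ in $D$ and $\tau_{B_r}\le Cr^{2s}$. If $D_n\uparrow D$, then
$G_{D_n}f\to G_Df$ pointwise. If $2s\le N$, removing one point from $D$ does
not change $G_Df$ at the other points.
\item If $D\subset B_\rho$, $x\in D$ and $g\ge0$, then
\[
\mathbb E_x\big[g(X_{T_D});\,X_{T_D}\notin B_\rho\big]
=G_D\big(\nu*(g\one_{B_\rho^c})\big)(x)
\le C\int_{B_\rho^c}\Big(\frac{\rho^2-|x|^2}{|y|^2-\rho^2}\Big)^s
\frac{g(y)}{|x-y|^N}\,dy .
\]
\item If $\varphi$ is smooth and constant outside a ball, then
$\mathbb E_x\varphi(X_{T_D})=\varphi(x)-G_D(\Ds\varphi)(x)$.
\end{enumerate}
\end{proposition}

\begin{definition}[\bf Local solution]\label{def:local}
Let $B$ be a ball and let $f$ be bounded. A function $w\in\mathbb L^1_s$,
locally bounded in $B$, is a local solution in $B$ with datum $f$ if for
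every ball $B'\Subset B$,
\begin{equation}\label{eq:rep}
w=G_{\Om\cap B'}\big(f+\nu*(w\one_{\RR^N\setminus B'})\big)\quad\text{in }B'.
\end{equation}
\end{definition}

This expresses that $\Ds w=f$ in $\Om\cap B$ and $w=0$ in $B\setminus\Om$. By
the strong Markov property, $G_\Om f$ is a local solution in every ball. The
regular $s$-harmonic functions in $\Om\cap B$ that vanish in $B\setminus\Om$,
considered in \cite{Bogdan,SW}, are local solutions with datum $0$. Notice
that if $w$ is a local solution in $B_r$ and $R>r$, then $w\one_{B_R}$ is a
local solution in $B_r$ with datum $f+\nu*(w\one_{B_R^c})$.

The next estimates are essentially contained in \cite{SW,BKK}. We include the
short proof.

\begin{lemma}\label{lem:upper}
Let $w$ be a local solution in $B_{2r}$ with datum $f$, let
$0<\theta\le1/2$, and set
$K:=\sup_{\Om\cap B_{2r}}|f|+\int_{B_r^c}|w|\nu\,dy$. Then
\[
|w|\le Cr^{2s}K\quad\text{in }B_r,\qquad
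|w|\le C_\theta K\,\tau_{\Om\cap B_{\theta r}}\quad\text{in }
\overline B_{\theta r/2}.
\]
\end{lemma}

\begin{proof}
By scaling, $r=1$. Let $x\in B_1$ and $3/2<\rho<2$. Then \eqref{eq:rep} and
Proposition~\ref{prop:green}(c) give
\[
|w(x)|\le CK+C\int_{B_\rho^c}(|y|^2-\rho^2)^{-s}|y|^{-N}|w(y)|\,dy .
\]
Integration in $\rho$ yields the first bound.

Next let $D:=\Om\cap B_\theta$. By \eqref{eq:rep} and the first bound,
$|w|\le CK\tau_D+CK\,G_D(\nu*\one_{B_\theta^c})$ in $B_\theta$. Choose a
smooth $\varphi\ge0$ that vanishes on $\overline B_{\theta/2}$ and equals $1$
outside $B_\theta$. For $x\in D\cap\overline B_{\theta/2}$, parts (c) and (d)
of Proposition~\ref{prop:green} give
\[
G_D(\nu*\one_{B_\theta^c})(x)\le\mathbb E_x\varphi(X_{T_D})
=-G_D(\Ds\varphi)(x)\le C_\theta\tau_D(x).\qedhere
\]
\end{proof}

\section{State and adjoint equations}\label{s:state}

In this section $s\in(0,1)$ is arbitrary. We begin with the local form of
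\eqref{eq:main1}. For $f=0$ and $b=0$ it is a H\"older boundary Harnack
principle.

\begin{theorem}\label{thm:holder}
There are $\gamma_0\in(0,1)$ and $C>0$, depending only on $N$ and $s$, with
the following property. Let $w$ and $h$ be local solutions in $B_4$. Assume
that the datum of $w$ is $f\in C^\gamma(B_4)$ with $0<\gamma\le\gamma_0$, and
that the datum of $h$ is a constant $b\ge0$. If $h\ge0$ in $\RR^N$ and
$b+\|h\|_{\mathbb L^1_s}=1$, then $h>0$ in $\Om\cap B_1$ and
\[
\|w/h\|_{C^\gamma(\Om\cap B_1)}\le
C\big(\|f\|_{C^\gamma(B_4)}+\|w\|_{\mathbb L_s^1}\big).
\]
\end{theorem}

\begin{proof}
We use the oscillation scheme of Krylov, as in \cite{RS14}, with a different
alternative in Step~3. We may assume that
$\|f\|_{C^\gamma}+\|w\|_{\mathbb L^1_s}\le\varepsilon_0$, where
$\varepsilon_0=\varepsilon_0(N,s)\le1$ will be chosen small. Fix a point of
$B_1$ and translate it to the origin. Then $w$ and $h$ are local solutions in
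$B_3$, and their $\mathbb L_s^1$ norms change by bounded factors. We write
$\tau_r:=\tau_{\Om\cap B_r}$.

{\bf Step 1}: For $r\le1$ and a local solution $v$ with datum $g$, set
\[
F_r[v]:=g+\nu*(v\one_{B_r^c}),\qquad a(r):=F_r[h](0).
\]
Lemma~\ref{lem:upper} gives $h\le Ca(1)$ in $B_1$. The normalization of $h$
therefore implies that $a(r)\ge a(1)\ge c$. Since $|x-y|\le2|y|$ for
$|x|<r\le|y|$, we also have
\begin{equation}\label{eq:Fh}
F_r[h]\ge c_0\,a(r)\quad\text{in }B_r .
\end{equation}
For $\theta\le1/2$ and $m\ge0$, the representation \eqref{eq:rep} shows that
\begin{equation}\label{eq:lower}
v\ge0\text{ in }B_r\ \text{ and }\ F_r[v]\ge m\text{ in }B_{\theta r}
\quad\Longrightarrow\quad v\ge m\,\tau_{\theta r}\text{ in }B_{\theta r}.
\end{equation}
In particular $h\ge c\tau_{1/2}$ in $B_{1/2}$. By Lemma~\ref{lem:upper},
$|w|\le C\varepsilon_0\tau_{1/2}\le h/2$ in $B_{1/4}$ if $\varepsilon_0$ is
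small.

{\bf Step 2}: Let $\theta\le1/2$ be fixed later, and put $\rho:=\theta/2$,
$r_j:=\rho^j/4$ and $d_j:=\rho^{j\gamma}$. We require that
$\rho^{\gamma_0}\ge1/2$. We construct nested closed intervals $I_j$ of length
$d_j$ such that $w/h\in I_j$ on $\Om\cap B_{r_j}$. By Step~1 we can take
$I_0=[-1/2,1/2]$.

Suppose that $I_0,\dots,I_j$ are given. Let $r:=r_j$, let $m_j$ be the
midpoint of $I_j$, and set $v:=w-m_jh$. If $r_{i+1}\le|y|<r_i$ with $i<j$,
then
\[
|v(y)|\le d_ih(y)\le d_j\rho^{-\gamma}(|y|/r)^\gamma h(y)
\le2d_j\,\frac{|y|}r\,h(y).
\]
Outside $B_{1/4}$ we use $|v|\le|w|+h$. We have
$|\nu(x-y)-\nu(y)|\le C\nu(y)|x|/|y|$ for $|x|\le|y|/2$. Hence, for
$x\in B_{\theta r}$,
\begin{equation}\label{eq:Fosc}
|F_r[v](x)-F_r[v](0)|\le\varepsilon_0r^\gamma+C\theta d_ja(r)+C\theta r
\le C_1(\varepsilon_0+\theta)\,d_j\,a(r).
\end{equation}
Here we used $r\le r^\gamma\le d_j$ and $a(r)\ge c$. The constant $C_1$
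depends only on $N$ and $s$. We fix $\theta$ and $\varepsilon_0$ so that
$C_1(\varepsilon_0+\theta)\le c_0/4$.

{\bf Step 3}: Choose the sign so that $\pm F_r[v](0)\ge0$, and let
$\tilde v:=\frac12d_jh\pm v$. Then $\tilde v\ge0$ in $B_r$. By \eqref{eq:Fh}
and \eqref{eq:Fosc}, $F_r[\tilde v]\ge\frac14c_0d_ja(r)$ in $B_{\theta r}$.
Using \eqref{eq:lower}, and then Lemma~\ref{lem:upper} for $h$, we obtain
\[
\tilde v\ge\tfrac14c_0\,d_j\,a(r)\,\tau_{\theta r}\ge c_1d_jh
\quad\text{in }B_{r_{j+1}},
\]
with $c_1=c_1(N,s)\in(0,1/2)$. Thus on $\Om\cap B_{r_{j+1}}$ the quotient
$w/h$ lies in a subinterval of $I_j$ of length $(1-c_1)d_j$. We fix
$\gamma_0$ with $\rho^{\gamma_0}\ge1-c_1$, and this completes the induction.

The oscillation of $w/h$ on $\Om\cap B_{r_j}$ is therefore at most
$(4r_j)^\gamma$. Since the center was an arbitrary point of $B_1$, the proof
is finished.
\end{proof}

We obtain \eqref{eq:main1} by extending $f$ to $\RR^N$ and taking
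$w=G_\Om f$ and $h$ a multiple of $\tau_\Om$.

\begin{remark}
{\em For $s>1/2$, both $x_N$ and $|x_N|^{2s-1}$ are $s$-harmonic in
$\{x_N\ne0\}$. Hence $\gamma_0\le2-2s$, and Theorem~\ref{thm:holder} has no
analogue for $s=1$. For $s<1/2$, an explicit exponent in \eqref{eq:main1} is
given in Corollary~\ref{cor:explicit}.}
\end{remark}

For the control problem we fix an open set $\omega\Subset\Om$ and an exponent
$\max\{1,\frac N{2s}\}<p<\infty$. Functions in $Z:=L^p(\omega)$ are extended
by zero.

\begin{corollary}\label{cor:S}
There is $\gamma>0$ such that $Sz:=G_\Om z/\tau_\Om$ defines a bounded
operator $S:Z\to C^\gamma(\bOm)$. If $z\ge0$ and $z\ne0$, then
$\min_{\bOm}Sz>0$.
\end{corollary}

\begin{proof}
By the explicit formula for its kernel, the Green operator of a ball maps
$L^p$ boundedly into $L^\infty$ and into $C^\gamma_{\rm loc}$ for some
$\gamma\in(0,\gamma_0]$. By monotonicity,
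$\|G_\Om z\|_\infty\le C\|z\|_Z$. Cover $\bOm$ by finitely many balls
$B_r(x)$ such that either $B_{4r}(x)\Subset\Om$ or
$B_{4r}(x)\cap\omega=\emptyset$.

On a ball of the first kind, $\tau_\Om$ is smooth and positive, and
$G_\Om z-G_{B_{4r}(x)}z$ is bounded and $s$-harmonic. This gives the H\"older
bound there. On a ball of the second kind we apply the rescaled
Theorem~\ref{thm:holder}.

Now let $z\ge0$ and $z\ne0$. Then $G_\Om z>0$ in $\Om$, which gives the lower
bound on balls of the first kind. On the others we apply
Theorem~\ref{thm:holder} with $w=\tau_\Om$ and $h$ a multiple of $G_\Om z$.
\end{proof}

\begin{definition}[\bf Adjoint state with a measure on $\bOm$]
Let $\mu\in\mathcal M(\bOm)=C(\bOm)^\star$. The adjoint state associated with
$\mu$ is the function $\xi=S^\star\mu\in L^{p'}(\omega)$ determined by
\[
\int_\omega\xi z\,dx=\int_{\bOm}Sz\,d\mu\qquad\forall\,z\in Z .
\]
\end{definition}

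By Corollary~\ref{cor:S}, $\xi$ exists, is unique, and satisfies
$\|\xi\|_{L^{p'}(\omega)}\le C\|\mu\|_{C^\gamma(\bOm)^\star}$. If $\mu$ is
carried by $\Om$, then $\xi$ is the restriction to $\omega$ of the Green
potential of $\mu/\tau_\Om$.

\section{Optimal control problem}\label{s:ocp}

Let $Z_{ad}\subset Z$ be nonempty, closed, convex and bounded. Let
$J:L^2(\Om)\times Z\to\RR$ be continuously differentiable, weakly lower
semicontinuous and Lipschitz on bounded sets. We take $u_b=\psi\tau_\Om$ with
$\psi\in C^\gamma(\bOm)$ and $\gamma$ as in Corollary~\ref{cor:S}. The state
constraint in \eqref{eq:ocp} then reads $Sz\le\psi$ on $\bOm$.

\begin{assumption}[\bf Weighted Slater condition]\label{ass:slater}
There are $\hat z\in Z_{ad}$ and $\varepsilon>0$ such that
$G_\Om\hat z\le u_b-\varepsilon\tau_\Om$ in $\Om$.
\end{assumption}

By Corollary~\ref{cor:S}, this holds for $u_b=0$ as soon as $Z_{ad}$ contains
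a nonzero $\hat z\le0$.

\begin{theorem}\label{thm:ocp}
Under Assumption~\ref{ass:slater} the following assertions hold.
\begin{enumerate}[(a)]
\item Problem \eqref{eq:ocp} has a solution. For each solution
$(\bar u,\bar z)$ there is a nonnegative $\bar\mu\in\mathcal M(\bOm)$ such
that $\bar\xi:=G_\Om J_u(\bar u,\bar z)+S^\star\bar\mu$ satisfies
\[
\int_\omega\big(\bar\xi+J_z(\bar u,\bar z)\big)(z-\bar z)\,dx\ge0\quad
\forall\,z\in Z_{ad},\qquad\int_{\bOm}(\psi-S\bar z)\,d\bar\mu=0 .
\]
\item Suppose that the state constraint is imposed only on a set
$\Sigma\subset\Om$ with $\dist(x,\Sigma)\le\varrho$ for all $x\in\Om$. Then
the optimal value decreases by at most $C\varrho^\gamma$, where $C$ does not
depend on $\Sigma$ or $\varrho$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The feasible set is nonempty and weakly compact, so a solution exists.
The function $S\hat z$ is an interior point of the convex set
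$\{g\in C(\bOm):g\le\psi\}$. The multiplier rule under the Slater condition
\cite[Section~6.1]{Troeltzsch} gives $\bar\mu$, and the symmetry of $G_\Om$
gives the formula for $\bar\xi$.

(b) Let $z\in Z_{ad}$ satisfy the constraint on $\Sigma$. By
Corollary~\ref{cor:S}, $Sz\le\psi+C\varrho^\gamma$ on $\bOm$. Hence
$(1-t)z+t\hat z$ is feasible for
$t=C\varrho^\gamma/(C\varrho^\gamma+\varepsilon)$. Its cost exceeds that of
$z$ by at most $Ct$.
\end{proof}

\section{Coercivity of the fractional Laplacian with singular weights}
\label{s:weight}

We first introduce the Taylor correction. For $|x|<|y|$ the Gegenbauer
expansion reads $\nu(x-y)=\sum_{j\ge0}\nu_j(x,y)$. Here $\nu_j$ is a
homogeneous polynomial of degree $j$ in $x$, and
\begin{equation}\label{eq:nuj}
|\nu_j(x,y)|\le C(1+j)^{N+1}|x|^j|y|^{-N-2s-j}\qquad(x\in\RR^N,\ y\ne0).
\end{equation}
Whenever the integrals converge, we set
\[
Q_kv(x):=-\sum_{j=0}^k\int\nu_j(x,y)v(y)\,dy,\qquad
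\|v\|_\kappa^2:=\int v^2|x|^{-N-2\kappa}\,dx .
\]
If $v$ vanishes near the origin, then $Q_kv\in\cP_k$ is the Taylor polynomial
of $\Ds v$ at the origin.

Let $Y$ be a spherical harmonic of degree $\ell$, extended to be homogeneous
of degree zero. For $N=1$ only $\ell=0,1$ occur. We recall the classical
formula (see e.g.\ \cite{DKK})
\begin{equation}\label{eq:power}
\Ds(|x|^\zeta Y)=\Lambda_\ell(\zeta)|x|^{\zeta-2s}Y,\qquad
x\ne0,\quad-N<\re\zeta<2s,
\end{equation}
where
\[
\Lambda_\ell(\zeta):=4^s\,\Pi\Big(\frac{\ell-\zeta}2\Big)
\Pi\Big(\frac{\ell+\zeta+N}2-s\Big),\qquad
\Pi(\lambda):=\frac{\Gamma(\lambda+s)}{\Gamma(\lambda)} .
\]
The function $\Lambda_\ell$ is meromorphic and
$\Lambda_\ell(2s-N-\zeta)=\Lambda_\ell(\zeta)$. Its poles in
$\{\re\zeta>-N\}$ lie in $2s+\NN_0$. The next lemma is the key observation of
the paper.

\begin{lemma}\label{lem:symbol}
Let $s\le1/2$, $k\in\NN_0$ and $k+2s\le\kappa\le k+1$. Set
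\begin{equation}\label{eq:delta}
\delta:=\tfrac12\min\{\kappa-k-2s,\;k+1-\kappa\}.
\end{equation}
Then for all $\ell$ and all real $t\ne0$,
\[
\re\Lambda_\ell(\kappa+it)\ge c\,\delta^2(1+k)^s .
\]
If $s=1/2$, then $\re\Lambda_\ell(k+1+it)\ge c_k\min\{t^2,1\}$ with $c_k>0$.
\end{lemma}

\begin{proof}
By conjugation we may assume that $t>0$. Put $y:=t/2$,
\[
x_1:=\frac{\ell-\kappa}2,\qquad x_2:=\frac{\ell+\kappa+N}2-s\ge\frac12,\qquad
\lambda_j:=x_j+iy .
\]
Then $\Lambda_\ell(\kappa+it)=4^s\,\overline{\Pi(\lambda_1)}\,\Pi(\lambda_2)$.

{\bf Step 1}: We estimate the arguments. We have
$\operatorname{Im}(\Gamma'/\Gamma)(x+iy)=\sum_{n\ge0}y/((x+n)^2+y^2)$.
Integrating over $x_j<x<x_j+s$, we find that $\Pi(\lambda_j)$ has the argument
\[
\vartheta_j=\int_E\frac{y\,d\xi}{(\xi-x_j)^2+y^2},\qquad
E:=\bigcup_{n\ge0}[-n-s,-n].
\]
The integrand is symmetric about $x_j$, decreases in $|\xi-x_j|$, and has
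integral $\pi$ over $\RR$.

The assumption on $\kappa$ gives
\begin{equation}\label{eq:x1}
x_1\in[-\tfrac12+\delta,\,-s-\delta]+\tfrac12\ZZ .
\end{equation}
Hence the reflection $2x_1-E$ of $E$ about $x_1$ is contained in
$[-1,-s]+\ZZ$, and it meets $E$ in a null set. By \eqref{eq:x1}, both sets
avoid $I:=(x_1-\delta,x_1+\delta)+\ZZ$. The periodized Poisson kernel
decreases with the distance to $x_1+\ZZ$, so the integral over $I$ is at
least $2\pi\delta$. Therefore $2\vartheta_1+2\pi\delta\le\pi$.

The set $E+s$ also meets $E$ in a null set, and both lie to the left of
$x_2$. The integral over $E+s$ is the larger one, so
$2\vartheta_2\le\pi/2$. Keeping only the terms $n\le|\lambda_2|$ gives
$\vartheta_2\ge cy/|\lambda_2|$. Since $\delta\le1/4$, we conclude that
\begin{equation}\label{eq:cos}
\cos(\vartheta_2-\vartheta_1)\ge\max\{\sin\pi\delta,\ \sin\vartheta_2\}
\ge c\max\{\delta,\ t/|\lambda_2|\}.
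\end{equation}

{\bf Step 2}: We estimate the moduli. For all $\lambda\in\mathbb C$,
\begin{equation}\label{eq:modulus}
|\Pi(\lambda)|\ge c\min\{1,\dist(\lambda,-\NN_0)\}\,(1+|\lambda|)^s .
\end{equation}
For $\re\lambda\ge0$ this follows from Stirling's formula. For $\re\lambda<0$
it then follows from the reflection formula
\[
\Pi(\lambda)=\frac{\sin\pi\lambda}{\sin\pi(\lambda+s)}\,\Pi(1-s-\lambda).
\]
By \eqref{eq:x1}, $\dist(\lambda_1,-\NN_0)\ge\max\{\delta,y\}$. Moreover
$|\lambda_2|\ge(1+k)/2$ and $1+|\lambda_1|\ge c_k|\lambda_2|$. Thus
\eqref{eq:modulus} gives
\[
|\Lambda_\ell(\kappa+it)|\ge c\,\delta(1+k)^s,\qquad
|\Lambda_\ell(\kappa+it)|\ge c_k\min\{1,t\}\,|\lambda_2|^{2s}.
\]
Multiplying these bounds by \eqref{eq:cos} proves both assertions.
\end{proof}

\begin{proposition}\label{prop:coercive}
Let $v\in H^s(\RR^N)$ have compact support in $\RR^N\setminus\{0\}$. Set
$W:=|x|^{2s-N-2\kappa}$ and
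\[
\mathcal B(v):=\cE(v,Wv)-\int(Q_kv)\,Wv\,dx .
\]
\begin{enumerate}[(a)]
\item If $s<1/2$ and $k+2s<\kappa<k+1$, then
$\mathcal B(v)\ge c\,\delta^2(1+k)^s\|v\|_\kappa^2$, with $\delta$ as in
\eqref{eq:delta}.
\item If $s=1/2$, $\kappa=k+1$ and $w:=|x|^{-\kappa}v$, then
$\mathcal B(v)\ge c_k\int|w(2x)-w(x)|^2|x|^{-N}\,dx$.
\end{enumerate}
\end{proposition}

\begin{proof}
By density we may assume that $v\in C_c^\infty(\RR^N\setminus\{0\})$. The
function $g:=\Ds v$ is smooth and is $O(|x|^{-N-2s})$ at infinity. Let $Y$
run through a real orthonormal basis of spherical harmonics, and consider the
entire functions $\hat v_Y(\zeta):=\int vY|x|^{-N-\zeta}\,dx$. By
\eqref{eq:power} and the symmetry of $\Lambda_\ell$,
\begin{equation}\label{eq:mellin}
\int gY|x|^{2s-N-\zeta}\,dx=\Lambda_\ell(\zeta)\hat v_Y(\zeta),\qquad
-N<\re\zeta<2s .
\end{equation}
Let $c_j$ be the integral over $\Sp$ of $Y$ times the homogeneous part of
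$Q_kv$ of degree $j$. The left-hand side of \eqref{eq:mellin} equals
\[
\int(g-\one_{B_1}Q_kv)\,Y|x|^{2s-N-\zeta}\,dx
+\sum_{j=0}^k\frac{c_j}{j+2s-\zeta}.
\]
This expression is meromorphic for $-N<\re\zeta<k+1+2s$. For $\re\zeta>k+2s$
the sum is equal to $-\int_{B_1^c}(Q_kv)Y|x|^{2s-N-\zeta}\,dx$. By analytic
continuation,
\[
\int(g-Q_kv)\,Y|x|^{2s-N-\zeta}\,dx=\Lambda_\ell(\zeta)\hat v_Y(\zeta),\qquad
k+2s<\re\zeta<k+1+2s .
\]
For $\kappa$ in this strip, $|x|^{-\kappa}v$ and $|x|^{2s-\kappa}(g-Q_kv)$
belong to $L^2(|x|^{-N}dx)$. Plancherel's theorem in the variables
$(\log|x|,x/|x|)$ gives
\begin{equation}\label{eq:plancherel}
\mathcal B(v)=\frac1{2\pi}\sum_Y\int_\RR\re\Lambda_\ell(\kappa+it)\,
|\hat v_Y(\kappa+it)|^2\,dt .
\end{equation}
Assertion (a) now follows from Lemma~\ref{lem:symbol}.

For (b), we use \eqref{eq:plancherel} with $\kappa=k+1$ and $s<1/2$, and let
$s\uparrow1/2$. The left-hand side is continuous in $s$, and the integrand is
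nonnegative by Lemma~\ref{lem:symbol}. We conclude by Fatou's lemma, the
second part of Lemma~\ref{lem:symbol}, and the inequality
$|2^{it}-1|^2\le4\min\{t^2,1\}$.
\end{proof}

We deduce an a priori estimate in which the set $\Om$ is arbitrary.

\begin{theorem}\label{thm:apriori}
Let $s<1/2$ and $k+2s<\kappa<k+1$. Let $F$ be bounded and $v=G_\Om F$. Assume
that $v=O(|x|^{\kappa'})$ as $x\to0$, for some $\kappa'>\kappa$. Then
\begin{equation}\label{eq:apriori}
c\,\delta^2(1+k)^s\,\|v\|_\kappa\le\|(F-Q_kv)\one_\Om\|_{\kappa-2s}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $\kappa'<k+1$. In this proof $C$ may depend on $v$,
$\kappa$ and $\kappa'$. Choose $0\le\eta\le1$ with $\eta=0$ in $B_1$ and
$\eta=1$ outside $B_2$, such that $\sqrt\eta$ and $\sqrt{1-\eta}$ are smooth.
Set $\eta_\varepsilon:=\eta(\cdot/\varepsilon)$, $a:=1-\eta_\varepsilon$ and
$b:=\eta_\varepsilon W$. Since $bv\in H^s_0(\Om)$, the equation gives
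\[
\mathcal B(\eta_\varepsilon v)=\int_\Om(F-Q_kv)\,bv\,dx
+\int Q_k(av)\,bv\,dx-\cE(av,bv).
\]
The first term is at most $\|(F-Q_kv)\one_\Om\|_{\kappa-2s}\|v\|_\kappa$. By
\eqref{eq:nuj}, $|Q_k(av)(x)|\le C\varepsilon^{\kappa'-2s-k}|x|^k$ for
$|x|\ge\varepsilon$. Hence the second term is at most
$C\varepsilon^{\kappa'-\kappa}\|v\|_\kappa$. For the third term, expanding
the products gives
\[
\cE(av,bv)=\cE(\sqrt{ab}\,v,\sqrt{ab}\,v)
-\frac12\iint v(x)v(y)\Big(\sqrt{a(x)b(y)}-\sqrt{a(y)b(x)}\Big)^2
\nu(x-y)\,dx\,dy .
\]
We insert $|v|\le C|x|^{\kappa'}$ in the last integral and rescale by
$\varepsilon$. The rescaled integrand vanishes unless $x$ or $y$ lies in
$B_2$. It is $O(|x-y|^{2-N-2s})$ near the diagonal, and it is
$O(|y|^{\kappa'-2\kappa-2N})$ for $x\in B_2$ and large $y$. It is thus
integrable, and $-\cE(av,bv)\le C\varepsilon^{2(\kappa'-\kappa)}$. We apply
Proposition~\ref{prop:coercive}(a) to $\eta_\varepsilon v$ and let
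$\varepsilon\to0$.
\end{proof}

\section{Higher regularity of the state}\label{s:higher}

We can now prove the main result of the paper. It contains \eqref{eq:main2},
and the datum needs to be regular at one point only.

\begin{theorem}\label{thm:schauder}
Let $s<1/2$ and $0<\gamma<1-2s$. There is a constant $C=C(N,s,\gamma)$ with
the following property. Let $\Om$ be any bounded open set, $x_0\in\bOm$ and
$k\in\NN_0$. Let $f$ be a Borel function such that
\begin{equation}\label{eq:datum}
|f(x)-T(x)|\le M|x-x_0|^{k+\gamma}\quad\text{in }\Om
\end{equation}
for some $T\in\cP_k$. Then there is $P\in\cP_k$ such that for all $x\in\Om$,
\begin{equation}\label{eq:schauder}
|G_\Om f(x)-G_\Om P(x)|\le C\,16^kM\,|x-x_0|^{k+\gamma}
\min\big\{|x-x_0|^{2s},\ \tau_\Om(x)\big\}.
\end{equation}
\end{theorem}

To pass from weighted integrals to pointwise bounds we need to localize the
equation. For $x\in B_{2r}$ set
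\begin{equation}\label{eq:R}
R_rv(x):=\sum_{j>k}\int_{B_{4r}^c}\nu_j(x,y)v(y)\,dy
-\sum_{j\le k}\int_{B_{4r}}\nu_j(x,y)v(y)\,dy .
\end{equation}
Then $\nu*(v\one_{B_{4r}^c})=R_rv-Q_kv$. Consequently, if $v=G_\Om F$, then
\begin{equation}\label{eq:localized}
v\one_{B_{4r}}\text{ is a local solution in }B_{2r}\text{ with datum }
F-Q_kv+R_rv .
\end{equation}

\begin{lemma}\label{lem:R}
Let $0<\gamma<1$, $\beta:=k+\gamma$ and $\kappa:=\beta+2s$. Suppose that
$\|v\one_{A_\rho}\|_\kappa\le1$ for all $\rho>0$. Then both sums in
\eqref{eq:R} are bounded by $C_\gamma(4r)^\beta$ in $B_{2r}$, and
$\int_{B_{4r}}|v|\nu\,dy\le C_\gamma(4r)^\beta$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:moment}
\int_{A_\rho}|v||y|^{-N-2s-j}\,dy\le
C\|v\one_{A_\rho}\|_\kappa\sup_{A_\rho}|y|^{\kappa-2s-j}.
\end{equation}
We sum over the dyadic annuli inside $B_{4r}$ if $j\le k$, and over those
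outside if $j>k$. In both cases the result is at most
$C_\gamma(4r)^{\beta-j}$. By \eqref{eq:nuj}, the term of index $j$ in
\eqref{eq:R} is at most $C_\gamma(1+j)^{N+1}2^{-j}(4r)^\beta$. This is
summable in $j$. The last assertion is the case $j=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:schauder}]
We may assume that $x_0=0$, $T=0$ and $M=1$. Let $\beta:=k+\gamma$ and
$\kappa:=\beta+2s$. Then $k+2s<\kappa<k+1$, and the number $\delta$ in
\eqref{eq:delta} depends only on $s$ and $\gamma$. For small $\varepsilon>0$
we work in the nonempty open set $D:=\Om\setminus\overline B_\varepsilon$. We
divide the proof into four steps.

{\bf Step 1}: We choose the polynomial. The linear map $P\mapsto Q_kG_DP-P$
is injective on $\cP_k$. Indeed, if $Q_kG_DP=P$, then
Theorem~\ref{thm:apriori} in $D$ gives $G_DP=0$, and so $P=0$. The map is
therefore bijective. Hence for every bounded $g$ there is a unique
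$P_g\in\cP_k$ such that
\[
v_g:=G_D(g-P_g)\qquad\text{satisfies}\qquad Q_kv_g=-P_g .
\]
The function $v_g$ depends linearly on $g$, and its definition does not
involve $\kappa$. Since $(g-P_g)-Q_kv_g=g$, Theorem~\ref{thm:apriori} with
the exponents $\kappa\pm\delta$ gives
\begin{equation}\label{eq:two}
\|v_g\|_{\kappa\pm\delta}\le C\|g\one_D\|_{\beta\pm\delta}.
\end{equation}

{\bf Step 2}: We estimate $v:=v_f$ on annuli. For $n\in\ZZ$ let
$f_n:=f\one_{D\cap A_{2^n}}$. Only finitely many of these functions are
nonzero, and $\|f_n\|_{\beta\pm\delta}\le C2^{\mp n\delta}$. Using both signs
in \eqref{eq:two}, we obtain for every $\rho>0$
\[
\|v\one_{A_\rho}\|_\kappa\le\sum_n\|v_{f_n}\one_{A_\rho}\|_\kappa
\le C\sum_{n\in\ZZ}\min\{2^{-n}\rho,\ 2^n/\rho\}^\delta\le C .
\]

{\bf Step 3}: We derive the pointwise bound. Let $x\in D$ and $r:=4|x|$. By
\eqref{eq:localized}, applied in $D$, the function $v\one_{B_{4r}}$ is a
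local solution in $B_{2r}$ with datum $f+R_rv$. By Step~2 and
Lemma~\ref{lem:R}, the number $K$ of Lemma~\ref{lem:upper} is at most
$C(4r)^\beta$. That lemma with $\theta=1/2$ gives
\begin{equation}\label{eq:eps}
|v(x)|\le C(16|x|)^\beta\,\tau_{D\cap B_{2|x|}}(x)
\le C\,16^k|x|^\beta\min\{|x|^{2s},\tau_\Om(x)\}.
\end{equation}

{\bf Step 4}: We let $\varepsilon\to0$. Fix $r$ with $\Om\subset B_{4r}$.
Then $P_f=-Q_kv$ is the second sum in \eqref{eq:R}. By Lemma~\ref{lem:R} it
is bounded independently of $\varepsilon$. Along a sequence
$\varepsilon\to0$ it converges to some $P\in\cP_k$. By
Proposition~\ref{prop:green}(b), $v\to G_\Om(f-P)$ pointwise in
$\Om\setminus\{0\}$. Thus \eqref{eq:eps} implies \eqref{eq:schauder} for
$x\ne0$. If $0\in\Om$, the case $x=0$ follows by continuity. The proof is
finished.
\end{proof}

\begin{corollary}\label{cor:explicit}
Let $s<1/2$.
\begin{enumerate}[(a)]
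\item If $0<\gamma<1-2s$, then
$[G_\Om f/\tau_\Om]_{C^\gamma(\bOm)}\le C(N,s,\gamma)\,[f]_{C^\gamma(\bOm)}$.
\item Let $f$ be bounded in $\RR^N$ and real analytic near $x_0\in\bOm$. Then
there are $P_k\in\cP_k$ such that $G_\Om P_k\to G_\Om f$ at a geometric rate,
uniformly in a neighborhood of $x_0$ that does not depend on $\Om$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a) we take $k=0$ and $x_0\in\Om$ in \eqref{eq:schauder}. The choice
$x=x_0$ shows that $P=G_\Om f(x_0)/\tau_\Om(x_0)$, and we divide by
$\tau_\Om(x)$. For (b), the Cauchy estimates give \eqref{eq:datum} for every
$k$, with $M=L^{k+1}$ and $L$ independent of $k$ and $\Om$.
\end{proof}

We next treat the borderline order. Here the constant depends on $\Om$.

\begin{theorem}\label{thm:half}
Let $s=1/2$, and assume \eqref{eq:datum} for some $k\in\NN_0$ and $\gamma>0$.
Then there is $P\in\cP_k$ such that
\[
G_\Om f(x)-G_\Om P(x)=O\Big(|x-x_0|^{k+1}\,\big|\log|x-x_0|\big|^{3/2}\Big)
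\quad\text{as }x\to x_0 .
\]
\end{theorem}

\begin{proof}
We may assume that $x_0=0$, $T=0$ and $\Om\subset B_1$. Let $\kappa:=k+1$,
and let $D$ be as above. The constants below do not depend on $\varepsilon$.
Let $v\in H^s_0(D)$. Since $v=0$ outside $B_1$, a telescoping sum and
Proposition~\ref{prop:coercive}(b) give
\begin{equation}\label{eq:tele}
\|v\one_{A_{2^{-n}}}\|_\kappa\le C\sqrt{n\,\mathcal B(v)},\qquad n\ge1 .
\end{equation}
In particular $\mathcal B(v)=0$ implies $v=0$. As in Step~1 above, we
therefore find $P\in\cP_k$ such that $v:=G_D(f-P)$ satisfies $Q_kv=-P$. By
\eqref{eq:tele},
\[
\mathcal B(v)=\int_DfWv\,dx\le
C\sum_{n\ge1}2^{-n\gamma}\sqrt{n\,\mathcal B(v)}.
\]
Hence $\mathcal B(v)\le C$, and also $\|v\|_{L^2}\le C$. Fix a nonzero
$0\le\varphi\in C_c^\infty(\Om\setminus\{0\})$. Testing $\Ds v=f-P$ with
$P\varphi$ shows that $P$ is bounded independently of $\varepsilon$.

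Now let $r$ be small. By \eqref{eq:moment} and \eqref{eq:tele}, the terms
$j\ne k$ in \eqref{eq:R} contribute at most $Cr^k|\log r|^{1/2}$. The same
bound holds for $\int_{B_{4r}\setminus B_r}|v|\nu\,dy$. In the term $j=k$ we
write $\int_{B_{4r}}=\int_{\RR^N}-\int_{B_1\setminus B_{4r}}$. The first
integral is the homogeneous part of $P$ of degree $k$. The second is at most
$Cr^k|\log r|^{3/2}$. Thus \eqref{eq:localized} and Lemma~\ref{lem:upper}
give $|v|\le Cr^{k+1}|\log r|^{3/2}$ in $B_r$. We conclude by letting
$\varepsilon\to0$ as in Step~4.
\end{proof}

At interior points the Schauder estimate holds whenever $\beta$ and
$\beta+2s$ are not integers. Among these exponents,
Theorem~\ref{thm:schauder} covers those with no integer between $\beta$ and
$\beta+2s$. We now show that the expansion fails for all the others. In
particular, for $s\ge1/2$ it fails for every such $\beta$.

\begin{theorem}\label{thm:sharp}
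Let $N\ge2$, $0<s<1$ and $\beta>0$. Assume that neither $\beta$ nor
$\kappa:=\beta+2s$ is an integer, and that $\beta<j<\kappa$ for some integer
$j$. Then there are a truncated circular cone $\Om\subset B_1$ with vertex
$0$ and a datum $f\in C^\beta(\overline B_1)$ such that no polynomial $P$, of
any degree, satisfies $G_\Om f-G_\Om P=O(|x|^\kappa)$ as $x\to0$.
\end{theorem}

\begin{proof}
Let $\Lambda(\zeta)$ be the operator on $\Sp$ that multiplies spherical
harmonics of degree $\ell$ by $\Lambda_\ell(\zeta)$. It has no pole at
$\kappa$, because $\beta$ is not an integer. By Stirling's formula, locally
uniformly in $\zeta$,
\begin{equation}\label{eq:stirling}
\Lambda_\ell(\zeta)=\ell^{2s}+O(\ell^{2s-1})\qquad(\ell\to\infty).
\end{equation}

{\bf Step 1}: We choose the cone. Let $\Sigma_\theta$ be the open spherical
cap of aperture $\theta\in(0,\pi)$ about $e_N$, and let
$H^s_0(\Sigma_\theta)$ be the closure of $C_c^\infty(\Sigma_\theta)$ in
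$H^s(\Sp)$. Set
\[
m(\theta):=\min\big\{\langle\Lambda(\kappa)\phi,\phi\rangle:\
\phi\in H_0^s(\Sigma_\theta),\ \|\phi\|_{L^2}=1\big\}.
\]
By \eqref{eq:stirling} and the compact embedding of $H^s$ into $L^2$, the
minimum is attained and $m(\theta)\to\infty$ as $\theta\to0$. The function
$m$ is continuous from the left by density. It is continuous from the right
by compactness, because $H^s_0(\Sigma_\theta)$ contains every $H^s$ function
supported in $\overline\Sigma_\theta$.

Since $-s<(j-\kappa)/2<0$, we have $\Lambda_j(\kappa)<0$. The spherical
harmonic $\operatorname{Im}(x_N+ix_1)^j$ vanishes at $-e_N$, so it is an
$H^1$ limit of smooth functions that vanish near $-e_N$. Thus $m(\theta)<0$
for $\theta$ close to $\pi$. We fix $\theta$ with $m(\theta)=0$ and a
corresponding minimizer $\phi$. Then
\begin{equation}\label{eq:kernel}
\langle\Lambda(\kappa)\phi,\psi\rangle=0\qquad
\forall\,\psi\in H^s_0(\Sigma_\theta).
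\end{equation}
Let $\Om:=\{0<|x|<1,\ x/|x|\in\Sigma_\theta\}$ and $f:=|x|^\beta g(x/|x|)$,
where $g$ is smooth and $\int_{\Sp}g\phi=1$.

{\bf Step 2}: Suppose that $v:=G_\Om(f-P)=O(|x|^\kappa)$. Define
\[
\hat v(\zeta):=\int_0^1v(r\,\cdot)\,r^{-\zeta-1}\,dr,\qquad
\Phi_\zeta(x):=|x|^{2s-N-\zeta}\phi(x/|x|).
\]
The function $\hat v$ is holomorphic in $\{\re\zeta<\kappa\}$ with values in
$L^2(\Sp)$, and $\|\hat v(\zeta)\|_{L^2}\le C/(\kappa-\re\zeta)$. Fix a
radial cutoff $\chi\in C_c^\infty(B_1)$ equal to $1$ near the origin.

Let first $-N<\re\zeta<-N/2$. By interpolation between $L^2$ and $H^1$, the
map $v\mapsto\hat v(\zeta)$ is bounded from $H^s_0(\Om)$ to
$H^s_0(\Sigma_\theta)$. A dyadic decomposition shows that
$\phi\mapsto\Phi_\zeta$ is continuous from $H^s(\Sp)$ to
$H^s_{\rm loc}\cap\mathbb L^1_s$, and that $\chi\Phi_\zeta\in H^s_0(\Om)$. By
density, \eqref{eq:mellin} gives
$\cE(v,\Phi_\zeta)=\langle\Lambda(\zeta)\phi,\hat v(\zeta)\rangle$, where the
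pairings are bilinear. Using \eqref{eq:kernel} and the equation for $v$, we
obtain
\begin{equation}\label{eq:resonance}
\big\langle(\Lambda(\zeta)-\Lambda(\kappa))\phi,\hat v(\zeta)\big\rangle
=\int_0^1\chi(r)r^{\kappa-\zeta-1}\,dr-\int P\chi\Phi_\zeta\,dx
+\cE\big(v,(1-\chi)\Phi_\zeta\big).
\end{equation}

By \eqref{eq:stirling} and $2s-1<s$, the function
$(\Lambda(\zeta)-\Lambda(\kappa))\phi$ is meromorphic with values in
$L^2(\Sp)$. It vanishes at $\zeta=\kappa$. The last term in
\eqref{eq:resonance} is holomorphic for $\re\zeta>-N$. The term containing
$P$ extends meromorphically, with poles in $2s+\NN_0$. Hence
\eqref{eq:resonance} extends to $-N<\re\zeta<\kappa$. As
$\zeta\uparrow\kappa$, the first term on the right tends to infinity, while
all the other terms remain bounded. This contradiction completes the proof.
\end{proof}

\section{Unique continuation from the boundary}\label{s:ucp}

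We say that $x_0\in\bOm$ is a \emph{corkscrew point} if there are $\theta>0$
and radii $r_n\to0$ such that $\Om\cap B_{r_n}(x_0)$ contains a ball of
radius $\theta r_n$. Interior points are corkscrew points, and so are all
boundary points of a Lipschitz domain.

\begin{lemma}\label{lem:jet}
Let $s<1/2$, $k+2s<\kappa'<k+1$, and let $0$ be a corkscrew point. Let $F$ be
bounded, with $F=T+O(|x|^{\kappa'-2s})$ in $\Om$ for some $T\in\cP_k$. If
$v=G_\Om F=O(|x|^{\kappa'})$, then $Q_kv=T$.
\end{lemma}

\begin{proof}
Let $q:=T-Q_kv$ and $r:=r_n$. By Lemma~\ref{lem:R},
\[
\Ds(v\one_{B_{4r}})=F-Q_kv+R_rv=q+O(r^{\kappa'-2s})
\quad\text{in }\mathcal D'(\Om\cap B_r).
\]
Let $\varphi\ge0$ be a fixed bump function, rescaled to the ball of radius
$\theta r$ contained in $\Om\cap B_r$. We test with $q\varphi$. All norms on
$\cP_k$ are equivalent, so
\[
\int q^2\varphi\,dx\ge cr^N\sup_{B_r}|q|^2,\qquad
|\Ds(q\varphi)|\le Cr^{-2s}\sup_{B_r}|q|,
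\]
with constants independent of $n$. It follows that
$\sup_{B_{r_n}}|q|\le Cr_n^{\kappa'-2s}$. Since $\kappa'-2s>k$, we get $q=0$.
\end{proof}

\begin{theorem}\label{thm:ucp}
Let $s<1/2$, let $x_0$ be a corkscrew point, and let $\Om\subset B_R(x_0)$.
\begin{enumerate}[(a)]
\item The polynomial $P$ in Theorem~\ref{thm:schauder} is unique.
\item Let $u=G_\Om(Vu+g)$, where $u,V,g$ are bounded and $g=0$ near $x_0$. If
$u=O(|x-x_0|^m)$ for every $m$, then $u\equiv0$.
\item Let $u=G_\Om(Vu)$, where $u,V$ are bounded and $u\not\equiv0$. If
$u=O(|x-x_0|^m)$ for an integer $m\ge1$, then
$m\le CR^2\|V\|_\infty^{1/s}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $x_0=0$.

(a) Let $P\in\cP_k$ be such that $v=G_\Om P=O(|x|^{k+\gamma+2s})$.
Lemma~\ref{lem:jet} gives $Q_kv=P$. Theorem~\ref{thm:apriori}, with
$\kappa=k+\gamma/2+2s$, then gives $v=0$. Hence $P=0$.

(b), (c) Suppose that $u=O(|x|^{k+1})$. Lemma~\ref{lem:jet} with $T=0$ gives
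$Q_ku=0$. Theorem~\ref{thm:apriori} with $\kappa=k+s+1/2$ then yields
\[
c(1+k)^s\|u\|_\kappa\le R^{2s}\|V\|_\infty\|u\|_\kappa
+\|g\one_\Om\|_{\kappa-2s}.
\]
For $g=0$ and $k=m-1$ this is (c). In case (b), let $g=0$ in $B_\rho$. For
all large $k$ we obtain $\|u\|_\kappa\le C\rho^{-\kappa}$, with $C$
independent of $k$. Letting $k\to\infty$ shows that $u=0$ in $B_\rho$. Thus
$u\in H^s(\RR^N)$ and $\Ds u$ both vanish in the nonempty open set
$\Om\cap B_\rho$. By \cite[Theorem~1.2]{GSU}, such a function vanishes
identically.
\end{proof}

\begin{remark}[\bf The range $s>1/2$]
{\em For $s>1/2$ our positive results are those of Sections~\ref{s:state}
and~\ref{s:ocp}, and we have not determined the best exponent $\gamma_0$.
Theorem~\ref{thm:sharp} excludes the full gain of $2s$ derivatives in this
range. It does not exclude expansions with a loss, such as the one in
Theorem~\ref{thm:half}. We leave this question open.}
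\end{remark}

\end{document}
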